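\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\newcommand{\dd}{{\rm d}}
\newcommand{\ddc}{{\rm dd}^c}
\newcommand{\dbar}{\overline\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cc}{\mathcal{C}}

\title[The sharp count of periodic points]{Hodge norms, Bowen balls and the sharp count of periodic points for holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a surjective holomorphic self-map of a compact K\"ahler manifold with one dynamical degree $d$ larger than all the others, and let $\delta$ be the second largest. We show that $f$ has $d^n+O((\sqrt{d\delta}+\epsilon)^n)$ isolated periodic points of period $n$, and that they equidistribute towards the Green measure with an explicit exponential speed. Both exponents are sharp. Asymptotically all of these points are hyperbolic. No assumption on the eigenvalues of $f^*$ is needed: we prove an optimal spectral gap in every bi-degree $(q,q)$, which implies that the action of $f$ on cohomology is simple.
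\end{abstract}

\maketitle

\noindent
{\bf Classification AMS 2020}: 32H50, 37F80, 32Q15, 37C25.

\section{Introduction}

Periodic points link the dynamics of a holomorphic map to its action on cohomology. When they are all isolated, the Lefschetz formula counts them. In general they may fill subvarieties of positive dimension, whose contribution to this formula is hard to control. Guedj conjectured that hyperbolic periodic points equidistribute towards a canonical measure as soon as one dynamical degree dominates the others \cite[Conj.~3.2]{Guedj}. See \cite{BLS,BD99,Cantat,DNT,DS16} for the classical cases and \cite{DS17} for a survey. We prove this for holomorphic maps, and we determine the exponents of the error terms for the number and the distribution of isolated periodic points.

Let $X$ be a connected compact K\"ahler manifold of dimension $k\geq1$ and let $f:X\to X$ be a surjective holomorphic map. For $0\leq q\leq k$, the {\it dynamical degree} $d_q$ is the spectral radius of $f^*$ on $H^{q,q}(X,\C)$. It is an eigenvalue of this operator, we have $d_0=1\leq d_k$, and $q\mapsto\log d_q$ is concave, see e.g. \cite{DNV}. Our first result concerns the other eigenvalues.

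\begin{theorem}\label{t:gap}
For $1\leq q\leq k-1$, the operator $f^*$ on $H^{q,q}(X,\C)$ has at most one eigenvalue, counted with algebraic multiplicity, of modulus larger than $\sqrt{d_{q-1}d_{q+1}}$.
\end{theorem}

The case $q=1$ is due to Diller--Favre \cite{DF} for surfaces and to Truong \cite{Truong} in any dimension. When $X$ is projective and $d_q^2>d_{q-1}d_{q+1}$, Hu--Jiang \cite{HJ} showed that the eigenvalues of modulus $d_q$ on numerical classes have no non-trivial Jordan block, see also \cite{Hu}.

Assume from now on that $f$ is {\it cohomologically hyperbolic}: there is an index $p$, necessarily positive, such that $d:=d_p>d_q$ for all $q\neq p$. By Theorem \ref{t:gap}, $d$ is then a simple eigenvalue on $H^{p,p}(X,\C)$ and the only one of maximal modulus. In the terminology of \cite{DNV}, the action of $f$ on cohomology is automatically {\it simple}.

Let $P_n$ be the number of isolated fixed points of $f^n$, counted with multiplicity. Assuming a simple action, Dinh--Nguy\^en--Vu \cite[Th.~1.3]{DNV} proved that $P_n\leq d^n+o(d^n)$, and Vu \cite{Vu} described the possible defect in terms of exotic periodic points. The equality $P_n=d^n+o(d^n)$ is known for $p=k$ \cite{DNT}. Luo--Zhou \cite{LZ1} recently obtained it, with the equidistribution of saddle points, for automorphisms with simple action. Their criterion in \cite{LZ2} also covers non-invertible maps, provided that the above upper bound holds and that some measure of entropy $\log d$ integrates the logarithm of the distance to the critical set. Under cohomological hyperbolicity alone they get $P_n=O(d^n)$. These results carry no rate. For surfaces, see also \cite{IU,Li}.

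Put $d_{k+1}:=0$ and
$$\delta:=\max(d_{p-1},d_{p+1}),\qquad a:=\log\frac d{d_{p-1}},\qquad b:=\log\frac d{d_{p+1}},\qquad \tau:=e^{-ab/(a+b)}.$$
For $p=k$ we read $b=\infty$ and $\tau=e^{-a}$. We have $\delta/d\leq\tau\leq\sqrt{\delta/d}<1$, and the middle inequality is strict unless $d_{p-1}=d_{p+1}$. Let $L_n$ denote the Lefschetz number of $f^n$. The following is the main result of the paper.

\begin{theorem}\label{t:count}
Let $f$ be a cohomologically hyperbolic holomorphic self-map of $X$. Then for every $\epsilon>0$ we have
$$P_n=L_n+O\big((\tau d+\epsilon)^n\big)\qquad\text{and}\qquad P_n=d^n+O\big((\sqrt{d\delta}+\epsilon)^n\big).$$
If $d_{p-1}\neq d_{p+1}$, the second estimate holds with $\epsilon=0$.
\end{theorem}

Since the action is simple, the Green currents $T^+$ and $T^-$ of \cite{DNV} are defined. Up to positive factors, they are the limits of $d^{-n}(f^n)^*\omega^p$ and $d^{-n}(f^n)_*\omega^{k-p}$, where $\omega$ is a K\"ahler form. We normalize them so that the {\it Green measure} $\mu:=T^+\wedge T^-$ has mass 1. Let $\mu_n$ be $d^{-n}$ times the sum of the Dirac masses at the isolated fixed points of $f^n$, counted with multiplicity.

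\begin{theorem}\label{t:equi}
Under the same hypothesis, for all $0<\alpha\leq1$ and $\epsilon>0$ there is a constant $C>0$ such that
$$|\langle\mu_n-\mu,\phi\rangle|\leq C\|\phi\|_{\Cc^\alpha}(\tau+\epsilon)^{\alpha n/2}$$
for every $n\geq 1$ and every $\Cc^\alpha$ function $\phi$ on $X$.
\end{theorem}

The numbers $\sqrt{d_{q-1}d_{q+1}}$, $\sqrt{d\delta}$ and $\tau^{\alpha/2}$ in these theorems cannot be lowered in general, and cohomological hyperbolicity cannot be dropped, see Remark \ref{r:sharp}.

For an endomorphism of $\P^k$ of algebraic degree $D\geq2$, we have $\tau=1/D$. In that case De Th\'elin--Dinh--Kaufmann \cite{DDK1} obtained an exponential speed with an unspecified exponent. They also treated H\'enon maps \cite{DDK2}, and Yap \cite{Yap} treated polarized maps of surfaces over number fields. The sharp exponent was known on $\P^1$, where Gauthier--Vigny \cite{GV}, following Favre--Rivera-Letelier \cite{FRL}, proved the slightly finer bound $(n/D^n)^{1/2}$ for $\alpha=1$.

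Let $S_n$ be the set of fixed points of $f^n$ at which $Df^n$ has $p$ eigenvalues of modulus $>1$ and $k-p$ eigenvalues of modulus $<1$. Such points are isolated and have multiplicity 1.

\begin{theorem}\label{t:saddle}
Under the same hypothesis, $P_n-\#S_n=o(d^n)$. In particular, $\#S_n\sim d^n$ and $S_n$ equidistributes towards $\mu$. If $p=k$, or if $f$ has no critical point (e.g. $f$ is an automorphism), then $P_n-\#S_n=O(\theta^nd^n)$ for some $\theta<1$.
\end{theorem}

We do not claim an optimal $\theta$. Meromorphic maps and correspondences are not covered, because we use Yomdin's theorem on smooth maps.

Section \ref{s:hodge} contains the proof of Theorem \ref{t:gap}. We follow Hodge norms along the K\"ahler forms $\omega+t(f^n)^*\omega$. A pointwise computation gives a small gap. It becomes optimal because growth exponents of Hodge norms are integers, a phenomenon familiar from \cite{Schmid}.

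In Section \ref{s:thom}, we compute $L_n$ with a Thom form concentrated very near the diagonal, using the dilations that underlie the theory of densities \cite{DS18}. A component of the set of almost periodic points contributes equally to $L_n$ and to $P_n$ unless it is large. In Section \ref{s:bowen}, we show that large components carry little mass, which gives Theorem \ref{t:count}. The key point is that an almost periodic orbit can be shifted cyclically, so that the component is large at a time when this costs the most volume. Theorems \ref{t:equi} and \ref{t:saddle} are proved in Sections \ref{s:equi} and \ref{s:saddle}.

\medskip\noindent
{\bf Main notation.} Distances on $X$ come from a fixed K\"ahler form $\omega$, and $\omega_i:=(f^i)^*\omega$. The exterior derivative is $\dd$, and $\ddc=\frac i\pi\partial\dbar$. The projections of $X\times X$ are $\pi_1,\pi_2$ and its diagonal is $\Delta$. The letter $C$ denotes positive constants independent of $n$. We write $A_n\preceq B_n$ if for each $\epsilon>0$ there is $C_\epsilon$ such that $A_n\leq C_\epsilon e^{\epsilon n}B_n$ for all $n$. Finally, we set $s:=a/(a+b)$, with $s=0$ if $p=k$, and $j_n:=\lfloor sn\rfloor$. Then $e^{-a(1-s)}=\tau$, and $e^{-bs}=\tau$ when $p<k$.

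\section{Hodge norms and action on cohomology}\label{s:hodge}

This section is devoted to Theorem \ref{t:gap} and to two cohomological estimates needed later. We refer to \cite[Ch.~6]{Voisin} for Hodge theory.

Let $\omega'$ be a smooth closed semi-positive $(1,1)$-form and put $\sigma_t:=\omega+t\omega'$ for $t>0$. The {\it Hodge norm} of a cohomology class $c$ is given by
$$\|c\|_t^2:=\min_\eta\int_X|\eta|^2_{\sigma_t}\,\sigma_t^k,$$
where $\eta$ runs over the smooth forms in $c$. The minimum is attained at the $\sigma_t$-harmonic form. Fix $1\leq q\leq k-1$ and two independent classes $c_1,c_2\in H^{q,q}(X,\C)$. Let $G(t)>0$ be their Gram determinant for this Hermitian norm.

\begin{lemma}\label{l:slope}
The function $G$ is rational, of degree bounded by a constant depending only on $X$. It satisfies $tG'(t)/G(t)\geq-2q+2^{-k}$ for all $t>0$.
\end{lemma}
\proof
The Lefschetz components $\gamma_i\in H^{i,i}(X,\C)$, $0\leq i\leq\min(q,k-q)$, of a class $c\in H^{q,q}(X,\C)$ form the unique solution of the linear system
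$$c=\sum_i\{\sigma_t\}^{q-i}\gamma_i,\qquad\{\sigma_t\}^{k-2i+1}\gamma_i=0.$$
By Weil's formula, $\|c\|_t^2$ is a universal linear combination of the numbers $\gamma_i\smallsmile\overline\gamma_i\smallsmile\{\sigma_t\}^{k-2i}$. Cramer's rule shows that it is a rational function of $t$ of bounded degree, without pole on $(0,\infty)$. The same then holds for $G$.

Fix $t_0>0$ and let $\eta$ be the $\sigma_{t_0}$-harmonic form in $c$. The function $\int|\eta|^2_{\sigma_t}\sigma_t^k-\|c\|_t^2$ is non-negative and vanishes at $t_0$, so its derivative at $t_0$ is zero. At a given point of $X$, choose a coframe $(\zeta_l)$ such that
$$\sigma_{t_0}=i\sum\zeta_l\wedge\overline\zeta_l,\qquad t_0\omega'=i\sum\theta_l\,\zeta_l\wedge\overline\zeta_l,\qquad0\leq\theta_l\leq1.$$
Write $\eta=\sum\eta_{IJ}\zeta_I\wedge\overline\zeta_J$ with $|I|=|J|=q$, and put $g_l:=1-\theta_l+\theta_lt/t_0$. Then
$$|\eta|^2_{\sigma_t}\sigma_t^k=\sum_{I,J}|\eta_{IJ}|^2\frac{g_1\cdots g_k}{\prod_{l\in I}g_l\prod_{l\in J}g_l}\,\sigma_{t_0}^k.$$
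Differentiating, we get
\begin{equation}\label{e:variation}
t\frac{\dd}{\dd t}\|c\|_t^2\Big|_{t=t_0}=-q\|c\|_{t_0}^2+\int_X\sum_{I,J}e_{IJ}|\eta_{IJ}|^2\sigma_{t_0}^k,\qquad e_{IJ}:=q-\sum_{l\in I\cap J}\theta_l+\sum_{l\notin I\cup J}\theta_l.
\end{equation}
All the $e_{IJ}$ are non-negative, and $e_{IJ}\geq1$ if $I\neq J$. Moreover, $e_{II}$ is the $\ell^1$ distance from $(\theta_l)$ to the indicator vector of $I$, so $e_{II}+e_{JJ}\geq2$ for $I\neq J$. Thus at each point $e_{IJ}\geq1$, except possibly for one pair $(I_0,I_0)$.

Suppose that $c\smallsmile\{\sigma_{t_0}\}^{k-q}=0$. The form $\eta\wedge\sigma_{t_0}^{k-q}$ is harmonic and exact, hence zero. This means that $\sum_I\eta_{II}=0$ at every point. By Cauchy--Schwarz, $|\eta_{I_0I_0}|^2\leq(2^k-1)\sum_{I\neq I_0}|\eta_{II}|^2$. So the integral in \eqref{e:variation} is at least $2^{-k}\|c\|^2_{t_0}$.

A change of basis of the plane spanned by $c_1,c_2$ multiplies $G$ by a constant. As $X$ is connected, $H^{k,k}(X,\C)$ is a line. So we may assume that $c_1,c_2$ are orthonormal at $t_0$ and that $c_1\smallsmile\{\sigma_{t_0}\}^{k-q}=0$. Then $G(t_0)=1$, and $G'(t_0)$ is the derivative of $\|c_1\|_t^2+\|c_2\|_t^2$ at $t_0$. It remains to apply \eqref{e:variation} to $c_1$ and $c_2$.
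\endproof

\begin{lemma}\label{l:integer}
There is a constant $C$ depending only on $X$ such that $G(t_1)\leq C(t_2/t_1)^{2q-1}G(t_2)$ for $0<t_1\leq t_2$.
\end{lemma}
\proof
We have $tG'/G=\sum\pm t/(t-z)$, where $z$ runs over the zeros and poles of $G$ in $\C$, repeated with multiplicity. Their number is bounded. So the function $e(t):=\sum_{z\neq0}\min(t/|z|,|z|/t)$ satisfies $\int_0^\infty e(t)\,\dd t/t\leq C$. We claim that
$$tG'(t)/G(t)\geq-2q+1-2^{k+1}e(t).$$
If $e(t)\geq2^{-k-1}$, this is contained in Lemma \ref{l:slope}. Otherwise, $tG'/G$ is within $2e(t)<2^{-k}$ of an integer, and Lemma \ref{l:slope} forces this integer to be at least $-2q+1$. We conclude by integrating the claim against $\dd t/t$.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:gap}.}
Let $\lambda_1,\lambda_2$ be the two eigenvalues of largest modulus, so that $|\lambda_1|=d_q$. We may assume that $\lambda_2$ exists and is not zero. Choose smooth closed $(q,q)$-forms $\alpha_1,\alpha_2$ whose classes span an invariant plane with these eigenvalues. Choose smooth closed forms $\beta_1,\beta_2$ such that $(\int\alpha_i\wedge\beta_l)$ is the identity matrix. We apply the above to
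$$\omega':=\omega_n,\qquad c_i:=(f^n)^*\{\alpha_i\},\qquad t_1:=(d_{q-1}/d_q)^n,\qquad t_2:=(d_q/d_{q+1})^n.$$
By log-concavity, $t_1\leq t_2$ and $\int\sigma_t^k\preceq\max_lt^ld_l^n=t^qd_q^n$ for $t\in[t_1,t_2]$.

Since $t\omega_n\leq\sigma_t$ and $\omega\leq\sigma_t$, we have $|(f^n)^*\alpha_i|_{\sigma_t}\leq Ct^{-q}$ and $|\beta_l|_{\sigma_t}\leq C$. Therefore,
$$G(t_2)\preceq t_2^{-2q}d_q^{2n}\qquad\text{and}\qquad\|\{\beta_l\}\|^2_{t_1}\preceq t_1^qd_q^n.$$
Cauchy--Schwarz and Lemma \ref{l:integer} now give
\begin{align*}
|\lambda_1\lambda_2|^{2n}=\big|\det\big(c_i\smallsmile\{\beta_l\}\big)\big|^2&\leq C\,G(t_1)\|\{\beta_1\}\|_{t_1}^2\|\{\beta_2\}\|_{t_1}^2\\
&\preceq(t_1/t_2)\,d_q^{4n}=(d_{q-1}d_{q+1})^nd_q^{2n}.
\end{align*}
Letting $n\to\infty$, we obtain $|\lambda_2|^2\leq d_{q-1}d_{q+1}$.
\hfill$\square$

\medskip

In the rest of the paper, $f$ is cohomologically hyperbolic. The first assertion below is known, see \cite[Prop.~5.8]{Dinh}.

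\begin{lemma}\label{l:lefschetz}
If $\alpha$ is a smooth $(q,q')$-form, then $\int|(f^n)^*\alpha|_\omega\,\omega^k\preceq(d_qd_{q'})^{n/2}$. Moreover, $L_n=d^n+O((d\delta)^{n/2})$.
\end{lemma}
\proof
We have $|(f^n)^*\alpha|_\omega\leq C\|\wedge^qDf^n\|\,\|\wedge^{q'}Df^n\|$ and $\|\wedge^qDf^n\|^2\omega^k\leq C\omega_n^q\wedge\omega^{k-q}$. Cauchy--Schwarz gives the first assertion. So the eigenvalues of $f^*$ on $H^{q,q'}(X,\C)$ have modulus at most $\sqrt{d\delta}$ when $(q,q')\neq(p,p)$. On $H^{p,p}(X,\C)$, Theorem \ref{t:gap} shows that $d$ is simple and that the other eigenvalues have modulus at most $\delta$. Finally, $L_n$ is the alternating sum of the $n$-th powers of all these eigenvalues.
\endproof

The next lemma says that intermediate times carry little volume. Mixed volumes of this type were used by De Th\'elin \cite{DeThelin} and Xie \cite{Xie}.

\begin{lemma}\label{l:mixed}
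Let $N\geq n$ and $0\leq i_1\leq\cdots\leq i_k\leq N$. Then $\int\omega_{i_1}\wedge\ldots\wedge\omega_{i_k}\leq Cd^N$. If some index $i_h$ lies in $[j_n,j_n+N-n]$, this integral is $\preceq\tau^nd^N$. The constants do not depend on $N$ or on the indices.
\end{lemma}
\proof
Let $M_q(t)$ be the norm of $d^{-t}(f^t)^*$ on $H^{q,q}(X,\C)$. By Theorem \ref{t:gap}, $M_p$ is bounded. For small $\epsilon>0$, we have $M_q(t)\leq C_\epsilon e^{-(a-\epsilon)t}$ if $q<p$, and $M_q(t)\leq C_\epsilon e^{-(b-\epsilon)t}$ if $q>p$. The integrand equals
$$(f^{i_1})^*\big(\omega\wedge(f^{i_2-i_1})^*(\omega\wedge\cdots)\big).$$
So, with $i_0:=0$ and $i_{k+1}:=N$, the integral is at most $Cd^N\prod_{l=0}^kM_{k-l}(i_{l+1}-i_l)$. All the factors are bounded.

If $k-h\geq p$, then $p<k$ and the factors with $l<h$ have degree $>p$. Their total time is $i_h\geq sn-1$. If $k-h<p$, the factors with $l\geq h$ have degree $<p$, and their total time is $N-i_h\geq(1-s)n$. In both cases the product is $\preceq\tau^n$ by the choice of $s$.
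\endproof

\section{Thom forms and almost periodic points}\label{s:thom}

Our aim in this section is to localize $L_n$ and $P_n$ on the components of the set of almost periodic points. Put $\widetilde\omega:=\pi_1^*\omega+\pi_2^*\omega$ and $U_r:=\{(x,y):\dist(x,y)<r\}$. Let $\varrho$ be a smooth function on $X\times X$ which is positive outside $\Delta$ and equal to $\dist(x,y)^2$ near $\Delta$. For a large constant $\kappa$, define
$$H_r:=\kappa\widetilde\omega+\ddc\log(r^2+\varrho).$$

\begin{lemma}\label{l:thom}
There are constants $\kappa,C>0$ and $0<r_0<1/2$ such that the following holds for $0<r\leq r_0$.
\begin{itemize}
\item[(1)] $H_r\geq\widetilde\omega$.
\item[(2)] There are a Thom form $\Theta_r$ of $\Delta$ and a $(2k-1)$-form $\Xi_r$, both smooth with compact support in $U_r$, such that $\Theta_r-\Theta_{r/2}=\dd\Xi_r$ and $|\Theta_r|_{H_r}+|\Xi_r|_{H_r}\leq C$.
\item[(3)] For $0<r'\leq r$, there is a smooth function $v$ with compact support in $U_r$ such that $CH_r+\ddc v$ is positive on $X\times X$ and is at least $H_{r'}$ on $U_{r/2}$.
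\end{itemize}
\end{lemma}
\proof
(1) Only points $(x,y)$ near $\Delta$ matter. Take holomorphic normal coordinates centered at $x$, with bounds uniform in $x$. They give coordinates $(z,z+w)$ on $X\times X$. The metric is Euclidean up to terms of order 2, so $E:=\varrho-|w|^2$ vanishes to order 4 at $(z,w)=(0,0)$.

At our point $z=0$. There, the derivatives of order $l\leq2$ of $E$ are $O(|w|^{4-l})$, and those of $(r^2+|w|^2)^{-1}$ are $O((r+|w|)^{-2-l})$. Hence $E/(r^2+|w|^2)$ is small and has bounded derivatives up to order 2. It follows that, uniformly in $r$,
$$\ddc\log(r^2+\varrho)=\ddc\log(r^2+|w|^2)+O(1).$$
The first term on the right is semi-positive, which gives (1) for $\kappa$ large.

For $|w|\leq2r$, this term is comparable to $r^{-2}\ddc|w|^2$. Thus on $U_r$ the metric $H_r$ is comparable to
\begin{equation}\label{e:model}
|\dd z|^2+r^{-2}|\dd w|^2.
\end{equation}
Up to constants, the metric \eqref{e:model} on $U_r$ is unaffected by a smooth change of coordinates preserving $\{w=0\}$.

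(2) The map $(x,\xi)\mapsto(x,\exp_x\xi)$ identifies $\{|\xi|<r\}\subset TX$ with $U_r$. Let $m_t$ be the multiplication by $t$ on the fibers of $TX$. Fix a Thom form $\Theta$ with compact support in $\{|\xi|<1\}$, see \cite[\S6]{BT}. Then $\Theta-m_2^*\Theta=\dd\Xi$ for some $\Xi$ with compact support in the same set. The forms $\Theta_r:=m_{1/r}^*\Theta$ and $\Xi_r:=m_{1/r}^*\Xi$ are bounded for \eqref{e:model}.

(3) Let $\chi$ be a cut-off function equal to 1 on $[0,1/4]$, with support in $[0,1)$. Set
$$v:=\chi(\varrho/r^2)\log\big((r'^2+\varrho)/r^2\big).$$
On $U_{r/2}$ we have $\ddc v=H_{r'}-\kappa\widetilde\omega\geq H_{r'}-\kappa H_r$. On $U_r\setminus U_{r/2}$, $v$ is a function of $\varrho/r^2$ with uniformly bounded $\Cc^2$ norm. As $\varrho$ vanishes to order 2 along $\{w=0\}$, the forms $\dd(\varrho/r^2)$ and $\ddc(\varrho/r^2)$ are bounded for \eqref{e:model}. So $\ddc v\geq-CH_r$ there.
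\endproof

Let $g_n:=({\rm id},f^n):X\to X\times X$. The form $h_r:=g_n^*H_r$ is K\"ahler, and
\begin{equation}\label{e:h}
h_r=\kappa(\omega_0+\omega_n)+\ddc u_r\quad\text{with}\quad|u_r|\leq C|\log r|,\qquad|g_n^*\Theta_r|\leq Ch_r^k.
\end{equation}
The Lefschetz formula reads $\int_Xg_n^*\Theta_r=L_n$. Let $B$ be a small ball around an isolated fixed point of $f^n$. For $r$ small enough, $\int_Bg_n^*\Theta_r$ is the local degree of $f^n-{\rm id}$, that is, the multiplicity of this point.

Consider the open set
$$W_r:=g_n^{-1}(U_r)=\{x\in X:\dist(x,f^n(x))<r\}.$$
For a connected component $V$ of $W_r$, put $L(V):=\int_Vg_n^*\Theta_r$. Let $P(V)$ be the number of isolated fixed points of $f^n$ in $V$, counted with multiplicity.

\begin{lemma}\label{l:component}
There are constants $C,c_0>0$, independent of $n$, $r$ and $V$, such that
$$P(V)+\int_V|g_n^*\Theta_r|\leq C\int_Vh_r^k,$$
and such that $P(V)=L(V)$ whenever $\diam V<c_0$.
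\end{lemma}
\proof
A compact subset of $W_r$ meets $V$ in a compact set. So Stokes' formula applies on $V$ to forms with compact support in $W_r$.

Let $B\subset V\cap W_{r/2}$ be a union of small disjoint balls around the isolated fixed points in $V$. For $r'$ small, \eqref{e:h} and Lemma \ref{l:thom}(3) give
$$P(V)=\int_Bg_n^*\Theta_{r'}\leq C\int_Bh_{r'}^k\leq C\int_Vg_n^*(CH_r+\ddc v)^k=C^{k+1}\int_Vh_r^k.$$
Together with \eqref{e:h}, this proves the inequality.

Choose $c_0$ so that any set of diameter $<c_0$ lies in a chart. If $\diam V<c_0$, the fixed points of $f^n$ in $V$ form a compact analytic subset of a chart, hence a finite set. By Lemma \ref{l:thom}(2), $L(V)=\int_Vg_n^*\Theta_{2^{-l}r}$ for every $l\geq0$. For $l$ large, this integral is $P(V)$.
\endproof

\section{Bowen balls and number of periodic points}\label{s:bowen}

We now show that most of the mass of $h_r^k$ on $W_r$ lies in small components, and we deduce Theorem \ref{t:count}. Define
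$$\dist_n(x,y):=\max_{0\leq i\leq n}\dist(f^i(x),f^i(y))\qquad\text{and}\qquad\Omega_n:=\omega_0+\cdots+\omega_n.$$
Let $B_n(x,\rho)$ and $\diam_n$ denote the open balls (Bowen balls) and the diameter for $\dist_n$. We use the reparametrization theorem of Yomdin \cite{Yomdin} in the following form, see also \cite[\S3]{Gromov87} and \cite{Buzzi}. It holds for any $\Cc^\infty$ self-map of a compact manifold of real dimension $2k$.

\begin{theorem}[Yomdin]\label{t:yomdin}
For every $\epsilon>0$, there are $\rho_\epsilon,C>0$ such that each ball $B_n(x,\rho_\epsilon)$ is covered by the images of at most $Ce^{\epsilon n}$ maps $\psi:[0,1]^{2k}\to X$ of class $\Cc^1$ satisfying $\|D(f^i\circ\psi)\|\leq C$ for $0\leq i\leq n$.
\end{theorem}

Fix $\epsilon>0$. Until the end of the proof of Proposition \ref{p:key}, constants may depend on $\epsilon$. Each image in Theorem \ref{t:yomdin} has mass $O(n^k)$ for $\Omega_n^k$. Applying the theorem with $\epsilon/2$, we find $\rho>0$ such that
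\begin{equation}\label{e:volume}
\int_{B_n(x,10\rho)}\Omega_n^k\leq Ce^{\epsilon n}\qquad\text{for all }x\text{ and }n.
\end{equation}
We take $\rho$ so small that each ball of radius $10\rho$ in $X$ carries holomorphic coordinates in which the metric and the distance are within a factor 2 of the Euclidean ones.

The first assertion below is Gromov's argument \cite{Gromov03}. The second one plays the role of the area--diameter inequality of Briend--Duval \cite{BD01}.

\begin{lemma}\label{l:bowen}
The following holds for all $x\in X$ and $n\geq1$.
\begin{itemize}
\item[(1)] A subset of $B_n(x,4\rho)$ which is $\rho/2$-separated for $\dist_n$ has at most $Ce^{\epsilon n}$ points.
\item[(2)] If $\gamma\subset B_n(x,3\rho)$ is a path and $0\leq j\leq n$, then
$$\big(\diam f^j(\gamma)\big)^2\leq Ce^{\epsilon n}\int_{B_n(x,4\rho)}\omega_j\wedge\Omega_n^{k-1}.$$
\item[(3)] For $0<r\leq r_0$, we have $\int_{B_n(x,\rho)}h_r^k\leq C(n|\log r|)^ke^{\epsilon n}$.
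\end{itemize}
\end{lemma}
\proof
Let $z_i$ be the coordinates on $B(f^i(x),10\rho)$. The map $F:=(z_i\circ f^i)_{0\leq i\leq n}$ embeds $B_n(x,10\rho)$ as a closed submanifold of the product of these charts, an open subset of $\C^{k(n+1)}$. It pulls back the Euclidean K\"ahler form to a form comparable to $\Omega_n$.

Put $c:=\rho/10$. By Lelong's inequality, a closed $k$-dimensional submanifold of a Euclidean ball of radius $c$ which passes through the center has volume at least $\pi^kc^{2k}/k!$. This bound does not depend on the ambient dimension.

(1) The Euclidean balls of radius $c$ centered at the images of the given points are disjoint and lie in the product of the charts. We conclude with \eqref{e:volume}.

(2) There is a component $\zeta$ of $z_j\circ f^j$ whose real or imaginary part maps $\gamma$ onto an interval of length $\ell\geq C^{-1}\diam f^j(\gamma)$. For $\lambda>0$, consider the embedding $(F,\lambda\zeta)$. The image of $\gamma$ contains the centers of at least $\lambda\ell/(2c)$ disjoint balls of radius $c$, and the preimages of these balls lie in $B_n(x,4\rho)$.

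Let $v_0$ and $v_1$ be the integrals of $\Omega_n^k$ and $\omega_j\wedge\Omega_n^{k-1}$ over $B_n(x,4\rho)$. Both are positive. Since $(i\dd\zeta\wedge\dd\overline\zeta)^2=0$ and $i\dd\zeta\wedge\dd\overline\zeta\leq C\omega_j$, Lelong's inequality gives
$$\lambda\ell\leq C\int_{B_n(x,4\rho)}\big(\Omega_n+\lambda^2i\dd\zeta\wedge\dd\overline\zeta\big)^k\leq C(v_0+\lambda^2v_1).$$
Taking $\lambda^2=v_0/v_1$, we get $\ell^2\leq Cv_0v_1$. We then bound $v_0$ by \eqref{e:volume}.

(3) For $0\leq l\leq k$, put $B^l:=B_n(x,\rho+l\rho/k)$. For $l<k$, there is a function $\chi=\prod_{i=0}^n\chi_i\circ f^i$ equal to 1 on $B^l$ and supported in $B^{l+1}$, where the $\chi_i:X\to[0,1]$ have bounded $\Cc^2$ norms. It satisfies $\pm\ddc\chi\leq Cn\Omega_n$. With $R:=h_r^{k-l-1}\wedge\Omega_n^l$, Stokes' formula and \eqref{e:h} yield
$$\int_{B^l}h_r\wedge R\leq\int\big(\kappa\chi(\omega_0+\omega_n)+u_r\ddc\chi\big)\wedge R\leq Cn|\log r|\int_{B^{l+1}}\Omega_n\wedge R.$$
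This is the Chern--Levine--Nirenberg argument. We apply it for $l=0,\ldots,k-1$ and use \eqref{e:volume}.
\endproof

\begin{proposition}\label{p:key}
For $r:=2^{-n^2}r_0$, we have
$$\sum_V(\diam_nV)^2\int_Vh_r^k\preceq(\tau d)^n,$$
where $V$ runs over the connected components of $W_r$.
\end{proposition}
\proof
Let $\Lambda\geq2$ be a Lipschitz constant of $f$. The number $\eta:=\Lambda^nr$ tends to 0 faster than any exponential, and we may assume that $\eta<\rho/4$. For $x\in W_r$ and $0\leq l\leq n$, we have $\dist(f^{n+l}(x),f^l(x))\leq\eta$. Hence
\begin{equation}\label{e:shift}
\big|\dist_n(f^i(x),f^i(y))-\dist_n(x,y)\big|\leq2\eta\qquad\text{for }x,y\in W_r\text{ and }0\leq i\leq n.
\end{equation}

Let $E$ be a maximal subset of $W_r$ which is $\rho$-separated for $\dist_n$. It has at most $C\Lambda^{2kn}$ points, and the balls $B_n(x,\rho)$, $x\in E$, cover $W_r$. For $x\in E$, let $D_x$ be the supremum of $\min(\rho,\diam_nV)$ over the components $V$ which meet $B_n(x,\rho)$. Since $\diam_nV\leq\diam X$, Lemma \ref{l:bowen}(3) gives
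\begin{equation}\label{e:sum}
\sum_V(\diam_nV)^2\int_Vh_r^k\leq Cn^{3k}e^{\epsilon n}\sum_{x\in E}D_x^2.
\end{equation}

Fix $x\in E$. Choose a component $V$ with $\diam_nV>D_x/2$ which contains a point $y$ of $B_n(x,\rho)$. Some path in $V$ starting from $y$ leaves $B_n(y,D_x/4)$. Stopping it at the first exit, we get a path $\gamma\subset W_r\cap B_n(x,2\rho)$ and a time $0\leq l\leq n$ with $\diam f^l(\gamma)\geq D_x/4$.

We now shift the time $l$ to $j_n$. Choose $i=i(x)\in\{0,\ldots,n\}$ such that $i+j_n$ equals $l$ or $l+n$. By \eqref{e:shift}, the path $f^i(\gamma)$ lies in $B_n(f^i(x),3\rho)$. Its image by $f^{j_n}$ has diameter at least $D_x/4-2\eta$. So Lemma \ref{l:bowen}(2) implies
$$D_x^2\leq Ce^{\epsilon n}\int_{B_n(f^i(x),4\rho)}\omega_{j_n}\wedge\Omega_n^{k-1}+C\eta^2.$$

For a fixed $i$, the points $f^i(x)$, $x\in E$, are distinct and $\rho/2$-separated by \eqref{e:shift}. By Lemma \ref{l:bowen}(1), a point of $X$ belongs to at most $Ce^{\epsilon n}$ of the balls $B_n(f^i(x),4\rho)$. Summing over $x$, we obtain
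$$\sum_{x\in E}D_x^2\leq Cne^{2\epsilon n}\int_X\omega_{j_n}\wedge\Omega_n^{k-1}+C\Lambda^{2kn}\eta^2.$$
The last term is negligible, and the integral is $\preceq(\tau d)^n$ by Lemma \ref{l:mixed} with $N=n$. As $\epsilon$ is arbitrary, \eqref{e:sum} gives the desired estimate.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:count}.}
With $r$ as above, Lemma \ref{l:component} and Proposition \ref{p:key} give
$$|P_n-L_n|\leq\sum_{\diam V\geq c_0}|P(V)-L(V)|\leq C\sum_V(\diam_nV)^2\int_Vh_r^k\preceq(\tau d)^n.$$
The other assertions follow from Lemma \ref{l:lefschetz}, because $\tau d\leq\sqrt{d\delta}$, with strict inequality when $d_{p-1}\neq d_{p+1}$.
\hfill$\square$

\section{Green measure and speed of equidistribution}\label{s:equi}

Here we prove Theorem \ref{t:equi} and discuss the sharpness of the results. We begin with the facts from \cite{DNV} that we need.

The classes $c^\pm$ of $T^\pm$ satisfy $f^*c^+=dc^+$, $f_*c^-=dc^-$ and $c^+\smallsmile c^-=1$. For a class $c$, let $\widetilde c$ denote its $\omega$-harmonic representative. Put
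$$T_l^+:=d^{-l}(f^l)^*\widetilde c^{\,+}\qquad\text{and}\qquad T_j^-:=d^{-j}(f^j)_*\widetilde c^{\,-}.$$
These are differences of positive closed currents of bounded mass, and they converge to $T^+$ and $T^-$ \cite[Prop.~5.9]{DNV}. The super-potential $\mathcal V_l$ of $T_l^+-\widetilde c^{\,+}$ converges, uniformly on $*$-bounded sets, to that of $T^+-\widetilde c^{\,+}$, which is continuous \cite[Prop.~5.5 and proof of Lemma 5.6]{DNV}. For a smooth function $\psi$, it follows that
\begin{equation}\label{e:green}
\langle T_l^+\wedge T_j^-,\psi\rangle=\langle\widetilde c^{\,+}\wedge T_j^-,\psi\rangle+\mathcal V_l(T_j^-\wedge\ddc\psi)\longrightarrow\langle\mu,\psi\rangle\quad\text{as }j,l\to\infty.
\end{equation}
When $p=k$, we have $T_j^-=T^-$ for all $j$, so $j$ need not tend to infinity.

We will use the following consequence of Stokes' formula and Cauchy--Schwarz. Let $h$ be a K\"ahler form, $\xi$ a smooth $(2k-1)$-form, and $\psi$ a smooth real function with $i\partial\psi\wedge\dbar\psi\leq\sigma$. Then, with $C$ depending only on $k$,
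\begin{equation}\label{e:stokes}
\Big|\int_X\psi\,\dd\xi\Big|\leq C\sup|\xi|_h\Big(\int_X\sigma\wedge h^{k-1}\Big)^{1/2}\Big(\int_Xh^k\Big)^{1/2}.
\end{equation}
When $\sigma$ is closed, the last two integrals depend only on cohomology classes.

Let $(\alpha_i)$ be a basis of the harmonic $(p,p)$-forms and $(\beta_i)$ the dual basis of harmonic $(k-p,k-p)$-forms. Theorem \ref{t:equi} only requires the case $m=m'=0$ of the next statement. The general case is used in Section \ref{s:saddle}.

\begin{proposition}\label{p:trace}
Let $0\leq m\leq m'$. Let $\psi$ be a smooth real function such that $|\psi|\leq1$ and $i\partial\psi\wedge\dbar\psi\leq\sigma$, where $\sigma$ is a smooth closed form cohomologous to $\omega_0+\omega_m+\omega_{m'}$. Put $N:=n+m'$. Then, uniformly in $m$, $m'$ and $\psi$,
$$\Big|d^{-N}\sum_i\int_X(\psi\circ f^{j_n})\,\beta_i\wedge(f^N)^*\alpha_i-\langle\mu,\psi\rangle\Big|\preceq\tau^{n/2}.$$
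\end{proposition}
\proof
Define an endomorphism $A_n$ of $H^{p,p}(X,\C)$ by
$$A_nc\smallsmile c':=d^{-N}\int_X(\psi\circ f^{j_n})\,\widetilde{c'}\wedge(f^N)^*\widetilde c\qquad\text{for }c'\in H^{k-p,k-p}(X,\C).$$
We have to estimate $\tr A_n$. By Lemma \ref{l:mixed}, $\|A_0\|\leq C$. Put $M:=d^{-1}f^*$ and note that $j_{n+1}-j_n\in\{0,1\}$.

\smallskip\noindent
{\bf Claim.} If $j_{n+1}=j_n$, then $\|A_{n+1}-A_nM\|\preceq\tau^{n/2}$. If $j_{n+1}=j_n+1$, then $\|A_{n+1}-MA_n\|\preceq\tau^{n/2}$.

\smallskip

Fix $c$ and $c'$. In the first case, write $f^*\widetilde c-\widetilde{f^*c}=\dd\xi$ with $\xi$ smooth and independent of $n$. Then
$$(A_{n+1}-A_nM)c\smallsmile c'=d^{-N-1}\int_X(\psi\circ f^{j_n})\,\dd\big(\widetilde{c'}\wedge(f^N)^*\xi\big).$$
The form in the last parentheses is bounded for $h:=\omega_0+\omega_N$. By Lemma \ref{l:mixed}, $\int h^k\leq Cd^N$ and $\int(f^{j_n})^*\sigma\wedge h^{k-1}\preceq\tau^nd^N$. So \eqref{e:stokes} gives the estimate.

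In the second case, recall that $f_*f^*=d_k\,{\rm id}$ on cohomology, and hence also $f^*f_*=d_k\,{\rm id}$. So we can write $\widetilde{c'}-d_k^{-1}f^*(\widetilde{f_*c'})=\dd\xi'$ with $\xi'$ smooth. We have $MA_nc\smallsmile c'=d^{-1}A_nc\smallsmile f_*c'$. Pulling back by $f$ the integral which defines this number, we find
$$(A_{n+1}-MA_n)c\smallsmile c'=d^{-N-1}\int_X(\psi\circ f^{j_{n+1}})\,\dd\big(\xi'\wedge(f^{N+1})^*\widetilde c\big).$$
We conclude as before, with $h:=\omega_0+\omega_{N+1}$. This proves the claim.

Let $\Pi c:=(c\smallsmile c^-)c^+$, so that $\Pi M=M\Pi=\Pi$. By the claim, the increments of the sequence $\tr(\Pi A_n)$ are $\preceq\tau^{n/2}$. Moreover,
$$\tr(\Pi A_n)=A_nc^+\smallsmile c^-=\langle T^+_{N-j_n}\wedge T^-_{j_n},\psi\rangle,$$
which tends to $\langle\mu,\psi\rangle$ by \eqref{e:green}. Hence $|\tr(\Pi A_n)-\langle\mu,\psi\rangle|\preceq\tau^{n/2}$.

The operators $Q_l:=M^l({\rm id}-\Pi)$ commute with $M$. By Theorem \ref{t:gap}, the spectral radius of $Q_1$ is at most $\delta/d<\tau^{1/2}$, so $\|Q_l\|\leq C\tau^{l/2}$. In both cases of the claim, we get for $0\leq l<n$
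$$|\tr(Q_lA_{n-l})-\tr(Q_{l+1}A_{n-l-1})|\preceq\tau^{n/2}.$$
Since $|\tr(Q_nA_0)|\leq C\tau^{n/2}$, summing over $l$ gives $|\tr(Q_0A_n)|\preceq\tau^{n/2}$. Finally, $\tr A_n=\tr(\Pi A_n)+\tr(Q_0A_n)$.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:equi}.}
Assume first that $\phi$ is smooth and real with $\|\phi\|_{\Cc^1}\leq1$. The function $\phi_n:=\phi\circ f^{j_n}$ satisfies $i\partial\phi_n\wedge\dbar\phi_n\leq C\omega_{j_n}$.

The map $f$ induces an automorphism of the possibly non-reduced complex space $\{f^n={\rm id}\}$, with inverse $f^{n-1}$. So it permutes the isolated fixed points and preserves their multiplicities. Thus $\mu_n$ is invariant and $\langle\mu_n,\phi\rangle=\langle\mu_n,\phi_n\rangle$.

Take $r:=2^{-n^2}r_0$. The oscillation of $\phi_n$ on a component $V$ of $W_r$ is at most $C\diam_nV$. If $\diam V<c_0$, the measures $d^n\mu_n$ and $g_n^*\Theta_r$ have the same integral on $V$. So, whatever the size of $V$, Lemma \ref{l:component} bounds its contribution to the left-hand side below by $C\diam_nV\int_Vh_r^k$. By Cauchy--Schwarz and Proposition \ref{p:key},
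$$\Big|d^n\langle\mu_n,\phi_n\rangle-\int_X\phi_n\,g_n^*\Theta_r\Big|\preceq(\tau d)^{n/2}\Big(\int_Xh_r^k\Big)^{1/2}\leq Cd^n\tau^{n/2}.$$

By the K\"unneth formula, the class of $\Delta$ contains a form
$$\Theta':=\sum_i\pi_1^*\beta_i\wedge\pi_2^*\alpha_i+\Theta'',$$
where $\Theta''$ is a finite sum of forms $\pi_1^*\beta\wedge\pi_2^*\beta'$ with $\beta'$ of pure bi-degree different from $(p,p)$. The difference $\Theta'-\Theta_r$ is the sum of the fixed exact form $\Theta'-\Theta_{r_0}$ and of the forms $\dd\Xi_t$ for $t=2^{-l}r_0$, $0\leq l<n^2$. We apply \eqref{e:stokes} to the pull-back of each of them by $g_n$, with $h=h_{r_0}$ or $h=h_t$. All these K\"ahler forms are cohomologous to $\kappa(\omega_0+\omega_n)$. So Lemmas \ref{l:thom}(2) and \ref{l:mixed} give
$$\Big|\int_X\phi_n\,g_n^*(\Theta'-\Theta_r)\Big|\preceq d^n\tau^{n/2}.$$
By Lemma \ref{l:lefschetz}, the contribution of $\Theta''$ is $\preceq(d\delta)^{n/2}\leq d^n\tau^{n/2}$. The remaining term is handled by Proposition \ref{p:trace}, applied to a fixed multiple of $\phi$ with $m=m'=0$. Altogether, $|\langle\mu_n-\mu,\phi\rangle|\preceq\tau^{n/2}$.

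Now let $\|\phi\|_{\Cc^\alpha}\leq1$. For $0<t\leq1$, there is a smooth function $\phi'$ with $\|\phi-\phi'\|_\infty\leq Ct^\alpha$ and $\|\phi'\|_{\Cc^1}\leq Ct^{\alpha-1}$. The mass of $\mu_n$ is bounded. Taking $t:=\tau^{n/2}$, we obtain $|\langle\mu_n-\mu,\phi\rangle|\preceq\tau^{\alpha n/2}$.
\hfill$\square$

\begin{remark}\label{r:sharp}\rm
(1) Let $X=(\C/\Z[i])^k$ and let $f$ be given by an integer matrix with eigenvalues $\lambda_1\geq\cdots\geq\lambda_p>1>\lambda_{p+1}\geq\cdots\geq\lambda_k>0$. Such matrices exist for all $1\leq p\leq k$. For $p=k$, take $2\,{\rm id}$. For $p<k$, take the multiplication by the square of a suitable unit in a totally real field of degree $k$. Then $d_q=(\lambda_1\cdots\lambda_q)^2$ and
$$P_n=d^n\prod_{i\leq p}(1-\lambda_i^{-n})^2\prod_{i>p}(1-\lambda_i^n)^2.$$
So $d^n-P_n$ is comparable to $(d\delta)^{n/2}$. When $p<k$, the number $d\lambda_{p+1}/\lambda_p=\sqrt{d_{p-1}d_{p+1}}$ is an eigenvalue on $H^{p,p}(X,\C)$. Thus Theorem \ref{t:gap} and the second estimate of Theorem \ref{t:count} are sharp in every dimension and for every index.

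(2) Suppose that $\mu$ dominates a positive multiple of $\omega^k$. Let $\phi$ be the $\alpha$-th power of the distance to the support of $\mu_n$. Its H\"older norm of exponent $\alpha$ is bounded, and a volume count gives $\langle\mu-\mu_n,\phi\rangle\geq C^{-1}d^{-\alpha n/(2k)}$. So Theorem \ref{t:equi} is sharp when, in addition, $\tau=d^{-1/k}$. This is the case for Latt\`es maps of $\P^k$, for the map $2\,{\rm id}$ above, and for the torus automorphisms given by direct sums of copies of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

(3) The maps $(z,w)\mapsto(z^2,w)$ and $(z,w)\mapsto(z^2,2w)$ of $\P^1\times\P^1$ have $d_1=d_2=2$. They satisfy $P_n=0$ and $P_n=2^{n+1}+2$ respectively. So both the lower and the upper bound can fail without cohomological hyperbolicity.
\end{remark}

\section{Hyperbolic periodic points}\label{s:saddle}

To prove Theorem \ref{t:saddle}, we apply Theorem \ref{t:equi} to a function which detects the lack of hyperbolicity along a piece of orbit. For integers $m\geq2$ and $m'$ with $|m'-2m|\leq1$, define
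$$\Omega:=\omega_0+\omega_m+\omega_{m'}\qquad\text{and}\qquad\phi_{m,m'}:=1-\binom kp\frac{\omega_0^{k-p}\wedge\omega_{m'}^p}{\Omega^k}.$$
This smooth function takes values in $[0,1]$. Since $\Omega\geq\omega$, its $\Cc^1$ norm is at most $\Lambda_1^m$ for some constant $\Lambda_1>1$. Put $\Sigma:=\sum_{q\neq p}\binom kq\omega_0^{k-q}\wedge\omega_{m'}^q$. Expanding $\Omega^k$ gives
\begin{equation}\label{e:phi}
\omega_m\wedge\Omega^{k-1}+\Sigma\leq\phi_{m,m'}\Omega^k\leq k\,\omega_m\wedge\Omega^{k-1}+\Sigma.
\end{equation}

\begin{lemma}\label{l:small}
We have $\langle\mu,\phi_{m,m'}\rangle\to0$ as $m\to\infty$. The convergence is exponential if $p=k$ or if $f$ has no critical point.
\end{lemma}
\proof
Write $\phi:=\phi_{m,m'}$. We apply Lemma \ref{l:mixed} with $n=m-1$ and $N=m'$ to the first term on the right of \eqref{e:phi}, and the inequality $\delta\leq\tau d$ to $\Sigma$. This gives
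\begin{equation}\label{e:L1}
\int_X\phi\,\omega_0^{k-p}\wedge\omega_{m'}^p\leq\int_X\phi\,\Omega^k\leq Cd^{m'}\tau^{m/2}.
\end{equation}

To control $\dd\phi$, we lift the graph to a Grassmann bundle, an idea of Dinh--Sibony \cite{DS16}. Let $Y$ be the bundle of complex $k$-planes tangent to $X^3$, with tautological bundle $\mathcal T$. For a large constant $\kappa'$, it has a K\"ahler form $\omega_Y$ in the class $\kappa'\{\omega\oplus\omega\oplus\omega\}-c_1(\mathcal T)$. Let $\Gamma:X\to Y$ be the Gauss map of the embedding $({\rm id},f^m,f^{m'})$.

The function $\phi$ is the pull-back by $\Gamma$ of a smooth function on $Y$ independent of $m,m'$. Hence $i\partial\phi\wedge\dbar\phi\leq C\Gamma^*\omega_Y$. Since $\Gamma^*\mathcal T\simeq TX$, the class of $\Gamma^*\omega_Y$ is $\kappa'\{\Omega\}-c_1(X)$. For $\kappa'$ large, $\kappa'\{\omega\}+c_1(X)$ is a K\"ahler class, and then so is $\kappa'\{\Omega\}+c_1(X)$. Thus $\Gamma^*\omega_Y$ is bounded by a closed form cohomologous to $2\kappa'\Omega$.

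Proposition \ref{p:trace} therefore applies to a fixed multiple of $\phi$. For every integer $t\geq0$, with $j:=j_t$ and $N:=t+m'$, it gives
\begin{equation}\label{e:mu-phi}
\langle\mu,\phi\rangle\leq Cd^{-N}\int_X(\phi\circ f^j)\,\omega^{k-p}\wedge\omega_N^p+C\tau^{t/3},
\end{equation}
where $C$ is independent of $t$ and $m$.

We always have $\omega_N\leq C^t\omega_{j+m'}$. If $f$ has no critical point, we also have $\omega\leq C^t\omega_j$. The same holds if $p=k$, because then $j=0$. In these cases, the integrand in \eqref{e:mu-phi} is at most $C^t(f^j)^*(\phi\,\omega_0^{k-p}\wedge\omega_{m'}^p)$. So \eqref{e:L1} yields $\langle\mu,\phi\rangle\leq C^{t+1}\tau^{m/2}+C\tau^{t/3}$. We take $t=\lfloor cm\rfloor$ with $c>0$ small.

In the general case, fix $t$ and an open neighborhood $U$ of the critical set of $f^j$. Outside $U$ we have $\omega\leq C_U\omega_j$. By \eqref{e:L1}, the contribution of $X\setminus U$ to \eqref{e:mu-phi} tends to 0 as $m\to\infty$. The upper limit of the contribution of $U$ is at most a constant times the mass of $T^+$ on $\overline U$. This mass can be made arbitrarily small, because $T^+$ does not charge proper analytic subsets \cite[Lemma 4.2 and Prop.~5.5]{DNV}. Hence $\limsup_m\langle\mu,\phi\rangle\leq C\tau^{t/3}$ for every $t$.
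\endproof

Fix an integer $R$ such that $\Lambda_1^{1/R}\tau^{1/3}<1$. For $n\geq2R$ and $i\in\Z$, put $n_i:=\lfloor in/R\rfloor$. Let $\phi_i$ be the function $\phi_{m,m'}$ with $m=n_{i+1}-n_i$ and $m'=n_{i+2}-n_i$. Note that $n_{i+R}=n_i+n$ and $\phi_{i+R}=\phi_i$.

\begin{lemma}\label{l:cone}
Let $\eta:=2^{-k}/(9k)$. If $f^n(x)=x$ and $\phi_i(f^{n_i}(x))\leq\eta$ for $0\leq i<R$, then $x\in S_n$.
\end{lemma}
\proof
At a point where $\phi_{m,m'}\leq\eta$, \eqref{e:phi} gives $\omega_m\leq k\eta\,\Omega\leq\Omega/9$, that is, $8\omega_m\leq\omega_0+\omega_{m'}$. So for $v\in T_xX$, the numbers $a_i:=|Df^{n_i}(x)v|$ satisfy
$$a_{i+1}\leq\tfrac12\max(a_i,a_{i+2})\qquad\text{for all }i\geq0.$$
If $a_{i+1}>a_i/2$ for some $i$, then $a_{i+2}\geq2a_{i+1}>0$, and by induction the sequence tends to infinity. Otherwise, it is at least halved at each step. Hence $Df^n(x)$ has no eigenvalue of modulus 1, and $a_2\leq a_0/4$ on its stable subspace.

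A vector of the unstable subspace has a backward orbit tending to 0. The same argument with time reversed gives $a_2\geq4a_0$ for such a vector. So the dimension $u$ of the unstable subspace is the number of singular values of $Df^{n_2}(x)$ which are larger than 1.

Let $e_q$ be the $q$-th elementary symmetric function of the squares of all the singular values, so that $e_q\omega^k=\binom kq\omega_0^{k-q}\wedge\omega_{n_2}^q$ at $x$. The largest of all the monomials involved occurs in $e_u$, so $e_p\leq2^ke_u$. If $u\neq p$, then \eqref{e:phi} gives $e_u\omega^k\leq\eta\,\Omega^k$, while $e_p\omega^k\geq(1-\eta)\Omega^k$. This contradicts the choice of $\eta$.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:saddle}.}
By Lemma \ref{l:cone}, the invariance of $\mu_n$ and Theorem \ref{t:equi}, we have
$$d^{-n}(P_n-\#S_n)\leq\eta^{-1}\sum_{i=0}^{R-1}\langle\mu_n,\phi_i\rangle\leq\eta^{-1}\sum_{i=0}^{R-1}\langle\mu,\phi_i\rangle+C\Lambda_1^{n/R}\tau^{n/3}.$$
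The last term decays exponentially by the choice of $R$. By Lemma \ref{l:small}, the sum tends to 0, and it does so exponentially fast if $p=k$ or if $f$ has no critical point. The assertions on the number and the distribution of the points of $S_n$ then follow from Theorems \ref{t:count} and \ref{t:equi}.
\hfill$\square$

\end{document}
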